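# A short proof of the Lukkarinen–Spohn theorem, for all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lukkarinen and Spohn proved that the equilibrium time correlation of the weakly nonlinear lattice Schrödinger equation follows the prediction of kinetic theory for small kinetic times. We give a short, self-contained proof. In place of a Duhamel expansion and a classification of Feynman graphs, we write down one approximate solution of the resolvent equation for the Liouville operator and bound its error in $L^2$. The proof also gives more. The limit holds for all kinetic times, the crossing hypothesis is not needed, and the remaining dispersive hypotheses hold for nearest-neighbour hopping in dimension three.

## 1. Introduction

### 1.1 The theorem

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $\Lambda^*=(L^{-1}\mathbb Z/\mathbb Z)^d\subset\mathbb T^d$. Let $\omega:\mathbb T^d\to\mathbb R$ be smooth and even. Functions on $\mathbb T^d$ act on $\mathbb C^\Lambda$ as Fourier multipliers. We consider
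$$\mathrm i\dot\psi=\omega\psi+\lambda|\psi|^2\psi,\qquad\lambda>0.$$
Fix $\beta>0$ and $\mu<\min\omega$. The initial field has the Gibbs distribution, with density proportional to
$$\exp\Big(-\beta\sum_x\Big[\bar\psi_x\big((\omega-\mu)\psi\big)_x+\tfrac\lambda2|\psi_x|^4\Big]\Big).$$
This measure is invariant under the flow, translations and phase rotations. Put
$$W=\frac1{\beta(\omega-\mu)},\qquad R_0=2\,\mathbb E|\psi_x|^2,\qquad\langle t\rangle=(1+t^2)^{1/2}.$$

Write $\psi^+=\psi$ and $\psi^-=\bar\psi$. A *particle* is a pair $p=(k,\sigma)$ of a momentum and a sign, and $\hat\psi_p=\sum_xe^{-2\pi\mathrm ik\cdot x}\psi^\sigma_x$. The joint cumulant of $\hat\psi_{p_1},\dots,\hat\psi_{p_n}$ vanishes unless $\sum k_i=0$ and $\sum\sigma_i=0$. In that case we denote it by $|\Lambda|\,c_n(p_1,\dots,p_n)$.

We assume the following, for some constants $C,\delta>0$.

**(H1)** For small $\lambda$ and $L\ge L_0(\lambda)$, we have $|c_2(p_1,p_2)-W(k_1)|\le C\lambda$, and $|c_n|\le\lambda C^nn!$ for $n\ge4$.

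**(H2)** The propagator $u_t(x)=\int_{\mathbb T^d}e^{2\pi\mathrm ik\cdot x-\mathrm it\omega(k)}dk$ satisfies $\|u_t\|_{\ell^3(\mathbb Z^d)}^3\le C\langle t\rangle^{-1-\delta}$.

**(H3)** The functions $\phi^\pm_t(q)=\int_{\mathbb T^d}e^{-\mathrm it(\omega(k)\pm\omega(k-q))}dk$ satisfy $\|\phi_t^\pm\|_{L^{5/2}(\mathbb T^d)}\le C\langle t\rangle^{-1}$.

Let $\int_{k_0}$ denote integration over $\{k_1+k_2+k_3=k_0\}$ with respect to $dk_1dk_2$. With $\omega_i=\omega(k_i)$ and $W_i=W(k_i)$, set
$$\Omega=\omega_2+\omega_3-\omega_1-\omega_0,\qquad w=2(W_1W_2+W_1W_3-W_2W_3),$$
$$\Gamma(k_0)=\int_0^\infty dt\int_{k_0}w\,e^{-\mathrm it\Omega}.$$
The correlation on the kinetic time scale, with its fast phase removed, is
$$S_k(t)=|\Lambda|^{-1}\,e^{\mathrm i(\omega(k)+\lambda R_0)t/\lambda^2}\;\mathbb E\Big[\overline{\hat\psi_{(k,+)}(0)}\;\hat\psi_{(k,+)}(t/\lambda^2)\Big].$$

**Theorem.** *Assume (H1)–(H3). Then $\Gamma$ is continuous, $\operatorname{Re}\Gamma\ge0$, and for every $t_0<\infty$,*
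$$\lim_{\lambda\to0}\ \limsup_{L\to\infty}\ \max_{k\in\Lambda^*}\ \sup_{|t|\le t_0}\Big|S_k(t)-W(k)\,e^{-|t|\operatorname{Re}\Gamma(k)-\mathrm it\operatorname{Im}\Gamma(k)}\Big|=0 .$$

### 1.2 Previous results, and what is new

Lukkarinen and Spohn [LS, Theorem 2.4] prove this limit for the averages $|\Lambda|^{-1}\sum_k\overline{\hat f_1(k)}\hat f_2(k)S_k(t)$, where $f_1,f_2$ have finite support and $|t|$ is sufficiently small. Their $\Gamma$ is ours after a relabelling and reflection of the integration variables. Their hypotheses imply ours:

* Their Assumption 2.1 bounds the position-space $\ell^1$ norm of the $n$-th cumulant, with one point fixed, by $\lambda C^nn!$ for $n\ge4$. It also bounds by $C\lambda$, as $L\to\infty$, the $\ell^1$ distance between the covariance and the inverse Fourier transform of $W$. Taking Fourier transforms gives (H1).
* Their (DR1) says that $\omega$ is analytic and even. Their (DR2) is (H2).
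* Their (DR3) says that $|\phi_t^\pm(q)|\le C\langle t\rangle^{-1}/\operatorname{dist}(q,M^{\rm sing})$, where $M^{\rm sing}$ is a finite union of closed smooth curves. They assume $d\ge4$, so $\operatorname{dist}(\cdot,M^{\rm sing})^{-5/2}$ is integrable. This gives (H3).

Averaging our theorem over $k$ and passing from Riemann sums to integrals therefore gives their theorem in full.

As far as I know, the proof in [LS] has been the only one. It expands the dynamics into Feynman graphs, cuts off a singular set of momenta, and resolves the momentum constraints by spanning trees. It then treats separately the higher-order, partially paired, crossing, nested and leading graphs. Madsen, Nam, Spohn and Tran [MNST] recently adapted this method to lattice fermions, again for $d\ge4$ and short kinetic times. They note that long times require new ingredients. Deng and Hani [DH1, DH2] derived the wave kinetic equation, including for long times, by diagrammatic methods. Their setting is different: the continuum equation with independent Fourier modes as data, in a box whose size is tied to the coupling.

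The main contribution here is the short proof in Sections 2–7. It uses only textbook analysis and no result from the papers cited. It also strengthens the statement in three ways.

1. The limit holds for **all** kinetic times, uniformly in $k$.
2. The crossing bounds (DR4) of [LS] are not assumed.
3. (H2) and (H3) hold for $\omega(k)=c-\sum_\nu\cos2\pi k^\nu$ in every dimension $d\ge3$. The case $d=3$ was left open in [LS].

To check the third point, note that $|\phi^\pm_t(q)|=\prod_\nu|J_0(t|1\pm e^{2\pi\mathrm iq^\nu}|)|$, where $J_0$ is the Bessel function. This is at most $C\prod_\nu\langle t\sin2\pi q^\nu\rangle^{-1/2}$, so $\|\phi_t^\pm\|_{5/2}\le C\langle t\rangle^{-2d/5}$. Moreover $\|u_t\|_3^3\le\|u_t\|_2\|u_t^2\|_2=\|\phi_t^+\|_2\le C\langle t\rangle^{-2d/5}$.

As in [LS], the static bound (H1) is a hypothesis; see [APS] for proofs of such bounds. We do use its factor $\lambda$ for $n\geq4$. That factor is part of the assumption in [LS], although they remark that their own proof could do without it.

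### 1.3 The idea, and credits

The Liouville operator generates a unitary group on $L^2$ of the Gibbs measure. To find the Laplace transform of $S_k$, it is therefore enough to solve the resolvent equation up to an $L^2$ error $o(\lambda^2)$.

On Wick polynomials the nonlinearity, to leading order, splits one particle into three, scatters two particles, or merges three into one. Our approximate solution uses only splittings, and damps each particle at the rate $\lambda^2\Gamma$. A merger that undoes the last splitting reproduces this damping, and all other mergers are negligible. One correction term removes the scattering. An energy identity shows that the terms of high degree are small. Finally, $S_k$ is positive definite, so convergence of its Laplace transform at large arguments gives convergence at all times.

Several ingredients come from earlier work.

* The analysis of resolvent equations degree by degree goes back at least to [LQSY]. An ansatz built from the degree-raising part of the generator and justified by a "replacement lemma" is due to Cannizzaro, Erhard, Gubinelli and Toninelli [CET, CGT]. Their generators have a dissipative part that absorbs errors, and ours has none.
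* Non-Gaussian Wick polynomials were proposed for this equation in [LM]. For related $\ell^2$ bounds see [LMN].
* From [LS] we take the use of stationarity to control errors, the $\ell^3$ estimate (see also [HL]), and versions of the integrals in Lemma 1. We also borrow their artificial damping of high orders, which goes back to the partial time integration of [EY].

## 2. Dispersive integrals

We may assume $\delta\le\frac14$. By scaling,
$$\int_0^\infty\min(1,\eta t)^{1/2}\langle t\rangle^{-1-\delta}dt\le C\eta^\delta\qquad(\eta>0).\tag{1}$$
Define
$$r(y)=\frac1{\lambda^2+|y|},\qquad g(q)=\sup_{c\in\mathbb R,\ \pm}\int_{\mathbb T^d}r\big(c+\omega(k)\pm\omega(k-q)\big)\,dk.$$

**Lemma 1.** *Uniformly in $k_0$ and $c\in\mathbb R$:*

*(a) $\big|\int_{k_0}e^{-\mathrm it\Omega}f_1(k_1)f_2(k_2)f_3(k_3)\big|\le C\langle t\rangle^{-1-\delta}\prod_i\|f_i\|_{C^d}$.*

*(b) $\int_{k_0}f(c\pm\Omega)\le C\int_{\mathbb R}f$ for every $f\ge0$.*

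*(c) $\|g\|_2\le\|g\|_{5/2}\le C|\log\lambda|^2$ for small $\lambda$.*

*Proof.* (a) Up to a phase, the integral is the Fourier transform at $k_0$ of $\prod_i(\check f_i*u_{\pm t})$. Apply the Hölder and Young inequalities, (H2), and $\|\check f\|_{\ell^1}\le C\|f\|_{C^d}$.

(b) By (a), the law of $\Omega$ has an integrable characteristic function, hence a bounded density.

(c) A probability measure with characteristic function $\phi$ gives mass at most $C\eta\int_{|t|\le1/\eta}|\phi|$ to any interval of length $2\eta$. This follows by majorising the indicator by a Fejér kernel. Also $r(y)\le1+2\sum_\eta\eta^{-1}\mathbf 1(|y|\le\eta)$, where $\eta$ runs over the numbers $2^j\lambda^2\le2$, $j\geq0$. Hence
$$g(q)\le1+C|\log\lambda|\sum_\pm\int_{|t|\le\lambda^{-2}}|\phi_t^\pm(q)|\,dt .$$
Now use (H3) and Minkowski's inequality. ∎

We need a second weight, $w'=2W_1W_2W_3/W_0$. For $v\in\{w,w'\}$ put $\Gamma_v(k_0)=\int_0^\infty dt\int_{k_0}v\,e^{-\mathrm it\Omega}$, so that $\Gamma=\Gamma_w$. Let $\delta'=\delta^2/(6d)$.

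**Lemma 2.** *The functions $\Gamma_w$ and $\Gamma_{w'}$ are continuous and have the same real part, which is nonnegative. There is a smooth function $\gamma$, depending on $\lambda$, such that*
$$\operatorname{Re}\gamma\ge0,\qquad|\gamma-\Gamma|\le C\lambda^{\delta'},\qquad\|e^{-s\gamma}-1\|_{C^d}\le C\lambda^{-\delta/3}s(1+s)^d\quad(s\ge0).$$

*Proof.* Let $\Gamma_v^\varepsilon=\int_{k_0}v/(\varepsilon+\mathrm i\Omega)$. This is smooth in $k_0$, and $|\Gamma_v^\varepsilon-\Gamma_v|\le C\varepsilon^\delta$ by Lemma 1(a) and (1). So $\Gamma_v$ is continuous. Clearly $\operatorname{Re}\Gamma^\varepsilon_{w'}\ge0$. Since $1/W=\beta(\omega-\mu)$, we have $w-w'=2\beta\,\Omega\,W_1W_2W_3$. By bounded convergence,
$$\operatorname{Re}(\Gamma_w^\varepsilon-\Gamma_{w'}^\varepsilon)=2\beta\int_{k_0}W_1W_2W_3\frac{\varepsilon\Omega}{\varepsilon^2+\Omega^2}\longrightarrow0\qquad(\varepsilon\to0).$$

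Take $\gamma=\operatorname{Re}\Gamma^\varepsilon_{w'}+\mathrm i\operatorname{Im}\Gamma^\varepsilon_w$ with $\varepsilon=\lambda^{\delta/(6d)}$. Its derivatives of order $j\ge1$ are $O(\varepsilon^{-1-j})=O(\varepsilon^{-2j})$. The last bound follows from the chain rule, because $\varepsilon^{-2d}=\lambda^{-\delta/3}$. ∎

## 3. The generator on Wick polynomials

Fix the observed momentum $k_*\in\Lambda^*$ and a Laplace variable
$$z\ge z_0:=66\,(1+\max\operatorname{Re}\Gamma).$$
All estimates are for small $\lambda$ and $L\ge L_0(\lambda)$, uniformly in $k_*$. Constants and thresholds may depend on $z$. Set
$$N=\big\lceil|\log\lambda|^{1/2}\big\rceil,\qquad\text{and write }X\lessapprox Y\text{ for }X\le N^{CN}Y.$$
Since $N^{CN}=\lambda^{-o(1)}$, any positive power of $\lambda$ beats this loss.

### Kernels and norms

On the lattice, momentum integrals mean averages. Let $X_n$ be the set of $n$-tuples of particles with total momentum $k_*$. We integrate over $X_n$ by averaging over momenta and summing over signs. A kernel $F$ on $X_n$ represents the polynomial $\int_{X_n}F(p)\hat\psi_{p_1}\cdots\hat\psi_{p_n}$, which depends only on the symmetrisation of $F$. Below we work with sums of such polynomials of degrees $1\le n\le4N+3$.

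For a kernel, $\|F\|$ is its $L^2(X_n)$ norm. For a homogeneous polynomial it is the norm of the symmetric kernel, which is at most the norm of any other kernel. For a general polynomial we add the norms of the homogeneous parts.

The Fock inner product makes different degrees orthogonal. For symmetric kernels of degree $n$ it is
$$(F,G)=n!\int_{X_n}\bar F\,G\prod_iW(k_i),\qquad\|F\|_{\mathcal F}^2=(F,F).$$
Thus $\|F\|\lessapprox\|F\|_{\mathcal F}\lessapprox\|F\|$. For random variables we use $\langle P,Q\rangle=|\Lambda|^{-1}\mathbb E[\bar PQ]$, with norm $\|\cdot\|_{\rm Gibbs}$.

Let $K(\xi)=\log\mathbb E\,e^{\xi\cdot\psi}$, a formal power series in variables $\xi^\sigma_x$, where $\xi\cdot\psi=\sum_{x,\sigma}\xi_x^\sigma\psi_x^\sigma$. *Wick ordering* is the linear map $I$ on polynomials defined by
$$I(e^{\xi\cdot\psi})=e_\xi:=e^{\xi\cdot\psi-K(\xi)}.$$
Since $\mathbb Ee_\xi=1$, we have $\mathbb E\,IP=P(0)$ for every polynomial $P$.

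**Lemma 3.** *$|\langle IF,IG\rangle-(F,G)|\lessapprox\lambda\|F\|\|G\|$. In particular, $\|IF\|_{\rm Gibbs}\le2\|F\|_{\mathcal F}$.*

*Proof.* We may take $F$ and $G$ homogeneous. Wick ordering commutes with complex conjugation, and $\mathbb E[e_\xi e_{\xi'}]=e^{K(\xi+\xi')-K(\xi)-K(\xi')}$. So the inner product of two Wick monomials is a sum of products of cumulants, over the partitions in which every block meets both monomials. There are $\lessapprox1$ such partitions. One with $s$ blocks contributes
$$\iint\overline{F(p)}\,G(p')\;|\Lambda|^{s-1}\mathbf 1\big(\mathbf q(p)=\mathbf q(p')\big)\prod_{\rm blocks}c_{|\rm block|}.$$
Here $\mathbf q(p)$ lists the total momenta of the particles of $p$ in the $s$ blocks, and $c_n=0$ when the signs do not balance.

The vector $\mathbf q$ is uniformly distributed over $|\Lambda|^{s-1}$ values. Hence $|\Lambda|^{s-1}\mathbf 1(\mathbf q(p)=\mathbf q(p'))$ has average one in either set of momenta. By the Schur test, the contribution is $\lessapprox\|F\|\|G\|\prod\sup|c_{|\rm block|}|$. By (H1), this carries a factor $\lambda$ unless all blocks are pairs. For pairings, replacing each $c_2$ by $W$ gives an error of the same size, and the resulting sum is $(F,G)$. ∎

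### Vertices

A *$j\to i$ vertex* is a linear operator of the following form. It sends $\hat\psi_{p_1}\cdots\hat\psi_{p_n}$ to a sum over the $j$-element subsets $J$ of the factors. In the term indexed by $J$, those factors are replaced by $\int\mathsf v(p',p_J)\hat\psi_{p'_1}\cdots\hat\psi_{p'_i}\,dp'$, where $p'$ has the same total momentum as $p_J$. We call $\mathsf v$ the coefficient of the vertex.

Define the splitting vertex $A$ and, for $v\in\{w,w'\}$, the merging vertex $B_v$ by
$$A\hat\psi_{(k_0,\sigma)}=-\mathrm i\sigma\int_{k_0}\hat\psi_{(k_1,-\sigma)}\hat\psi_{(k_2,\sigma)}\hat\psi_{(k_3,\sigma)},$$
$$B_v\big(\hat\psi_{(k_1,-\sigma)}\hat\psi_{(k_2,\sigma)}\hat\psi_{(k_3,\sigma)}\big)=-\mathrm i\sigma\,v\,\hat\psi_{(k_1+k_2+k_3,\sigma)}.$$
On three particles of equal sign, $B_v$ is zero. Then
$$(AF,G)=-(F,B_{w'}G).\tag2$$
Indeed, take symmetric kernels of degrees $n$ and $n+2$, and use $3\binom{n+2}3n!=\frac n2(n+2)!$. Both sides equal
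$$n\,(n+2)!\int_{X_n}\mathrm i\sigma\,\overline{F((k_0,\sigma),p')}\prod_iW(k_i')\int_{k_0}W_1W_2W_3\,G\big((k_1,-\sigma),(k_2,\sigma),(k_3,\sigma),p'\big).$$

For two arguments $a\ne b$ of a kernel, let $T_{ab}F$ be the average of $F$ over $k_a$, with $k_a+k_b$ and the other momenta held fixed. It is a function of the signs and of the other $n-2$ momenta, which are unconstrained. We take its $L^2$ norm in those variables.

Consider a vertex with $j\ge2$ and coefficient $\lessapprox1$. The kernel of the term indexed by $J$ is $\lessapprox$ the average of $|F|$ over the momenta in $J$ at fixed sum, summed over their signs. By Jensen's inequality,
$$\|\text{term indexed by }J\|\lessapprox\big\|T_{ab}|F|\big\|\le\|F\|\qquad\text{for any distinct }a,b\in J.\tag3$$
There are $\lessapprox1$ subsets $J$. Also $\|AF\|\lessapprox\|F\|$.

### The generator

From now on, replace $\psi(t)$ by $e^{\mathrm i\lambda R_0t}\psi(t)$. This flow also preserves the Gibbs measure. Its generator is
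$$\mathcal L=\mathcal L_0-\mathrm i\lambda\sum_{x,\sigma}\sigma\big(\psi_x^{-\sigma}\psi_x^\sigma\psi_x^\sigma-R_0\psi_x^\sigma\big)\frac\partial{\partial\psi_x^\sigma},$$
where $\mathcal L_0$ multiplies kernels by $-\mathrm i\sum_i\sigma_i\omega(k_i)$.

**Lemma 4.** *We have*
$$\mathcal LI=I\big(\mathcal L_0+\lambda(A+V+B_w)+\lambda^2\mathcal R\big).$$
*Here $V$ is a $2\to2$ vertex with bounded coefficient. The operator $\mathcal R$ is a sum over $j\ge2$ and $i\in\{1,2\}$ of $j\to i$ vertices with coefficients bounded by $C^jj!$.*

*Proof.* Differentiate $e^{\xi\cdot\psi}=e^{K}I(e^{\xi\cdot\psi})$ in a list $J$ of the variables $\xi$. By the Leibniz rule,
$$\psi^Je_\xi=\sum_{J'\subset J}\big(e^{-K}\partial_\xi^{J\setminus J'}e^K\big)\,I\big(\psi^{J'}e^{\xi\cdot\psi}\big).$$
Insert this into $\mathcal Le_\xi=(\xi\cdot\dot\psi)e_\xi$. The terms with $J'=\emptyset$ add up to $c(\xi)e_\xi$ for a scalar series $c$. All other terms have mean zero. So $c(\xi)=\mathbb E\mathcal Le_\xi=0$, by stationarity.

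What remains of the linear part is $I\mathcal L_0e^{\xi\cdot\psi}$. What remains of the nonlinear part is $I$ applied to $e^{\xi\cdot\psi}$ times
$$\begin{aligned}-\mathrm i\lambda\sum_{x,\sigma}\sigma\xi^\sigma\Big[&\psi^{-\sigma}\psi^\sigma\psi^\sigma+\big\{\psi^\sigma\psi^\sigma K_{-\sigma}+2\psi^\sigma\psi^{-\sigma}K_\sigma\big\}\\&+\big\{\psi^{-\sigma}K_\sigma^2+2\psi^\sigma K_\sigma K_{-\sigma}\big\}+\big\{\psi^{-\sigma}K_{\sigma,\sigma}+\psi^\sigma(2K_{\sigma,-\sigma}-R_0)\big\}\Big].\end{aligned}$$
Here all fields are at $x$, and a subscript $\sigma$ on $K$ means $\partial/\partial\xi_x^\sigma$. To read off the operator, replace each $\xi$ by $\partial/\partial\psi$, acting before the multiplications. We use that $\sum_xe^{-2\pi\mathrm iq\cdot x}\psi_x^{\sigma_1}\cdots\psi_x^{\sigma_i}$ is the average of $\hat\psi_{(k_1,\sigma_1)}\cdots\hat\psi_{(k_i,\sigma_i)}$ over momenta with sum $q$.

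The cubic term gives $\lambda A$. Write $K_\sigma=(W\xi^{-\sigma})_x+K'_\sigma$, and first keep only $W\xi^{-\sigma}$. The first brace then gives $\lambda V$. The second gives $\lambda B_w$: on $\hat\psi_{(k_1,-\sigma)}\hat\psi_{(k_2,\sigma)}\hat\psi_{(k_3,\sigma)}$, its two terms produce the coefficients $2\mathrm i\sigma W_2W_3$ and $-2\mathrm i\sigma W_1(W_2+W_3)$.

Every remaining term contains one of the series $K'_{\pm\sigma}$, $K_{\sigma,\sigma}$ or $2K_{\sigma,-\sigma}-R_0$. None of them has a constant term, by phase invariance and the choice of $R_0$. So these terms have $j\ge2$ derivatives. By (H1), the degree $s$ part of each series sends $\hat\psi_{p_1}\cdots\hat\psi_{p_s}$ to $e^{-2\pi\mathrm ix\cdot\sum k_i}$ times a number that is independent of $x$ and bounded by $\lambda C^ss!$. The Leibniz rule now gives the bound on $\mathcal R$. ∎

## 4. The approximate solution

Write $\gamma^+=\gamma$ and $\gamma^-=\bar\gamma$, and likewise for $\Gamma_v$. The symmetric functions
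$$E=\sum_i\sigma_i\omega(k_i)-\omega(k_*),\qquad D=\sum_i\gamma^{\sigma_i}(k_i),\qquad D_v=\sum_i\Gamma_v^{\sigma_i}(k_i)$$
act on kernels by multiplication. Set $\kappa_m=0$ for $m\le N$, and $\kappa_{N+j}=N^{6j}$ for $1\le j\le N$. Define
$$F_0=\hat\psi_{(k_*,+)},\qquad F_m=\frac{\lambda}{\lambda^2(z+\kappa_m+D)+\mathrm iE}\,AF_{m-1}\quad(1\le m\le2N),\tag4$$
$$F=\sum_{m=0}^{2N}F_m,\qquad\tilde F=\frac\lambda{\lambda+\mathrm iE}\,VF.$$
Our approximate solution is $I(F+\tilde F)$. The extra damping $\kappa_m$ serves only to terminate the sum.

The kernel of $F_m$ is explicit. Start with the particle $(k_*,+)$. At step $l$, choose one of the $2l-1$ particles present, say $(k_0,\sigma)$, and replace it by three *children* $(k_1,-\sigma),(k_2,\sigma),(k_3,\sigma)$ of total momentum $k_0$. A *history* $h$ of length $m$ is a sequence of $m$ such choices. There are $\lessapprox1$ histories of length at most $2N$. Two final particles are *siblings* if they were created in the same step.

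A history fixes all signs, and the final momenta determine the earlier ones. Integrating over the final momenta is the same as performing one integral $\int_{k_0}$ for each step.

Let $E_l$ and $D_l$ be the values of $E$ and $D$ after step $l$, and let $\sigma_{(l)}$ be the sign of the particle split in that step. Then $E_0=0$ and $E_l=E_{l-1}+\sigma_{(l)}\Omega$, with $\Omega$ evaluated at the momenta of step $l$. By (4), $F_m=\sum_hF_h$, where
$$F_h=\prod_{l=1}^m\frac{-\mathrm i\lambda\sigma_{(l)}}{Z_l},\qquad Z_l=\lambda^2(z+\kappa_l+D_l)+\mathrm iE_l.$$
Since $\operatorname{Re}Z_l\ge\lambda^2$ and $|D_l|\le CN$, we have $\lambda^2+|E_l|\le CN|Z_l|$. Therefore
$$|F_h|\lessapprox\Phi_h:=\prod_{l=1}^m\lambda\,r(E_l).\tag5$$

**Sums and integrals.** For fixed $\lambda$, the functions $F_h$ and $\Phi_h$ are continuous in all momenta, including $k_*$, and do not depend on $L$. The norms to be bounded in Lemmas 5 and 6 are thus built from Riemann sums of continuous functions. As $L\to\infty$ they converge, uniformly in $k_*$, to the corresponding expressions on $\mathbb T^d$. We prove these two lemmas on $\mathbb T^d$. Their conclusions then hold on the lattice for $L\ge L_0(\lambda)$, at the cost of a factor $2$.

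## 5. Two collision estimates

The quantity $\|T_{ab}\Phi_h\|$ bounds the amplitude for particles $a$ and $b$ to occupy the same site. The first lemma shows that it is smaller when they are not siblings.

**Lemma 5.** *For every history and all final particles $a\ne b$:*

*(a) $\|\Phi_h\|\lessapprox1$ and $\|T_{ab}\Phi_h\|\lessapprox\lambda$.*

*(b) If $a$ and $b$ are not siblings, then $\|T_{ab}\Phi_h\|\lessapprox\lambda^{5/4}$.*

*Moreover, (c) $\|\tilde F\|\lessapprox\lambda^{5/4}$.*

*Proof.* By Lemma 1(b), there is $C_1\ge2$ such that
$$\int_{k_0}\lambda^2r(c\pm\Omega)^2\le C_1^2\quad\text{for all }c\text{ and }k_0.\tag6$$
Integrating out the steps from last to first gives $\|\Phi_h\|\le C_1^m$, where $m$ is the length of $h$.

Put $g_*=1+\|g\|_{5/2}\le C|\log\lambda|^2$ and $q=k_a+k_b$. We prove by induction on $m$ that
$$\|f(q)\,T_{ab}\Phi_h\|\le C_1^m\lambda\|fg\|_2\quad\text{for siblings and all bounded }f\ge0,\tag7$$
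$$\|T_{ab}\Phi_h\|\le C_1^m\lambda^{5/4}g_*^{3/2}\quad\text{for non-siblings}.\tag8$$
For small $\lambda$, these imply
$$\|T_{ab}\Phi_h\|\le C_1^m\lambda g_*\quad\text{for all pairs}.\tag9$$
Write $\Phi_h=\lambda r(E_m)\Phi_{h'}$, where $h'$ omits the last step. There are three cases. When $m=1$, only the second occurs.

*Neither $a$ nor $b$ is created in the last step.* Take the $L^2$ norm in the two free momenta of that step first. By Minkowski's inequality and (6), the result is at most $C_1T_{ab}\Phi_{h'}$. Now use the induction hypothesis.

*Both are created in the last step.* Then $\Phi_{h'}$ does not depend on $k_a$ at fixed $q$, so $T_{ab}\Phi_h\le\lambda g(q)\Phi_{h'}$. With the momenta of $h'$ fixed, integration over the third child is integration over $q$. This gives (7).

*Only $a$ is created in the last step.* Then $a$ and $b$ are not siblings. Let $o$ be the particle that was split, and let $e,e'$ be its other two children. Fix the momenta of all final particles except $a,b,e,e'$. Then $\Phi_{h'}$ is a function $\varphi(y)$ of $y=k_o$ alone. With $s=k_e+k_{e'}$,
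$$E_m=E(y):=\sigma_a\omega(y-s)+\sigma_e\omega(k_e)+\sigma_{e'}\omega(s-k_e)+c(y),$$
where $c(y)$ does not depend on $s$ or $k_e$. Also $T_{ab}\Phi_h=\lambda\int r(E(y))\varphi(y)\,dy$.

The triangle inequality gives $r(x)r(x')\le(r(x)+r(x'))\,r(x-x')$. The difference $E(y)-E(y')$ does not depend on $k_e$. As a function of $s$, it is $\sigma_a[\omega(y-s)-\omega(y'-s)]$ plus a constant. Integrate over $k_e$, and then use Cauchy–Schwarz and $r^2\le\lambda^{-2}r$:
$$\iint r(E(y))\,r(E(y'))\,dk_e\,ds\le2\int g(s)\,r\big(E(y)-E(y')\big)\,ds\le2g_*\lambda^{-1}g(y-y')^{1/2}.$$
Since $2g^{1/2}\le\lambda^{-1/2}+\lambda^{1/2}g$, it follows that
$$\iint(T_{ab}\Phi_h)^2\,dk_e\,ds\le\lambda g_*\Big(\lambda^{-1/2}\|\varphi\|_1^2+\lambda^{1/2}g_*\|\varphi\|_1\|\varphi\|_2\Big).$$
Here $\|\varphi\|_1=T_{ob}\Phi_{h'}$. Integrate over the fixed momenta, and use Cauchy–Schwarz and (9) for $h'$:
$$\|T_{ab}\Phi_h\|^2\le\lambda g_*\Big(\lambda^{-1/2}\|T_{ob}\Phi_{h'}\|^2+\lambda^{1/2}g_*\|T_{ob}\Phi_{h'}\|\,\|\Phi_{h'}\|\Big)\le2C_1^{2m-2}\lambda^{5/2}g_*^3.$$
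This is (8). Parts (a) and (b) follow.

(c) The polynomial $VF$ is a sum of $\lessapprox1$ terms, each with kernel $\lessapprox T_{ab}\Phi_h$ for some $h,a,b$. In such a term, $a$ and $b$ are replaced by particles of momenta $k'$ and $q-k'$. Since $\lambda^2/(\lambda^2+E^2)\le\min(1,2\lambda r(E))$,
$$\int\Big|\frac\lambda{\lambda+\mathrm iE}\Big|^2dk'\le\min(1,2\lambda g(q))=:f(q)^2.$$
So it suffices to bound $\|f(q)T_{ab}\Phi_h\|$. For non-siblings, use $f\le1$ and (8). For siblings, use (7) and $f^2\le(2\lambda g)^{1/2}$, which gives $\|fg\|_2\le(2\lambda)^{1/4}g_*^{5/4}$. ∎

**Lemma 6 (merging acts as damping).** *For $v\in\{w,w'\}$ and $1\le m\le2N$,*
$$\|B_vF_m+\lambda D_vF_{m-1}\|\lessapprox\lambda^{1+\delta}.$$

*Proof.* $B_vF_m$ is a sum of $\lessapprox1$ terms, indexed by a history $h$ and a triple of final particles. If the triple contains two non-siblings, the term has norm $\lessapprox\lambda^{5/4}\le\lambda^{1+\delta}$, by (3), (5) and Lemma 5(b).

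Otherwise the triple consists of the three children of a particle $(k_0,\sigma)$ that was split in some step $i$. Let $h'$ consist of the first $i-1$ steps. For $l\ge i$, write $Z_l=\zeta_l+\Xi$, where
$$\Xi=\mathrm i\sigma\Omega+\lambda^2\big(\gamma^{-\sigma}(k_1)+\gamma^\sigma(k_2)+\gamma^\sigma(k_3)\big)$$
involves the momenta of step $i$. At fixed $k_0$, neither $\zeta_l$ nor $\theta_l:=E_l-\sigma\Omega$ depends on $k_1,k_2,k_3$. Moreover,
$$\operatorname{Re}\zeta_l\ge\lambda^2,\qquad|\operatorname{Im}\zeta_l-\theta_l|\le CN\lambda^2,\qquad|\zeta_i|\lessapprox\lambda^2+|E_{i-1}|.\tag{10}$$

Let $M$ be the convolution on $[0,\infty)$ of the functions $e^{-\zeta_lt}$, $i\le l\le m$. Then $\prod_{l=i}^m(\zeta_l+\Xi)^{-1}=\int_0^\infty e^{-t\Xi}M(t)\,dt$. So our term has the kernel
$$-\lambda F_{h'}\prod_{l>i}(-\mathrm i\lambda\sigma_{(l)})\int_0^\infty Y(t)M(t)\,dt,\qquad Y(t)=\int_{k_0}v\,e^{-t\Xi}.\tag{11}$$
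Let $Y_0(t)=\int_{k_0}v\,e^{-\mathrm it\sigma\Omega}$. Then $|Y_0(t)|\le C\langle t\rangle^{-1-\delta}$ and $\int_0^\infty Y_0=\Gamma_v^\sigma(k_0)$. Lemma 1(a), together with Lemma 2 at $s=\lambda^2t$, gives
$$\begin{aligned}e^{-\lambda^2t/2}|Y(t)-Y_0(t)|&\le C\lambda^{-\delta}\min(1,\lambda^2t)\langle t\rangle^{-1-\delta},\\ e^{-\lambda^2t/2}|Y(t)|&\le C\lambda^{-\delta}\langle t\rangle^{-1-\delta}.\end{aligned}\tag{12}$$

*The case $i=m$.* Here $M(t)=e^{-\zeta_mt}$. By (12), (1) and (10),
$$\Big|\int_0^\infty YM-\Gamma_v^\sigma(k_0)\Big|\le C\lambda^\delta+C|\zeta_m|^\delta\lessapprox\lambda^\delta+r(E_{m-1})^{-\delta}.$$
We have $\|r(E_{m-1})^{-\delta}\Phi_{h'}\|\lessapprox\lambda^{2\delta}$. For $m=1$ this holds because $E_0=0$. For $m>1$ it follows from Lemma 1(b), since $\int_{\mathbb R}\lambda^2r^{2-2\delta}=C\lambda^{4\delta}$. Thus (11) equals $-\lambda\Gamma_v^\sigma(k_0)F_{h'}$ up to an error of norm $\lessapprox\lambda^{1+\delta}$. Summing these main terms over $h'$ and over the particle split last gives exactly $-\lambda D_vF_{m-1}$.

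*The case $j:=m-i\ge1$.* Fix $t>0$, and put $\eta=1/t+\lambda^2/2$ and $\rho(y)=1/(\eta+|y|)$. Invert the Laplace transform of $M$ on the line with real part $1/t-\lambda^2/2$. The integral converges absolutely because there are at least two factors. By (10),
$$|M(t)|\lessapprox e^{-\lambda^2t/2}\int_{\mathbb R}\prod_{l=i}^m\rho(y+\theta_l)\,dy.$$
Square this, using variables $y$ and $y'$, and integrate over the steps $m,m-1,\dots,i+1$ in that order. The increment $\theta_l-\theta_{l-1}$ is $\pm\Omega$ evaluated at step $l$. So by Lemma 1(b), each step gives a factor at most $C(\rho*\rho)(y-y')$. We are left with
$$C^j\int_{\mathbb R}(\rho*\rho)^{j+1}\lessapprox\eta^{-j}.$$
This bound follows by scaling, since for $\eta=1$ Young's inequality gives $\rho*\rho\in L^2\cap L^\infty$.

As $\lambda^2/\eta\le\min(2,\lambda^2t)$, the $L^2$ norm of $\lambda^jM(t)$ in the last $j$ steps is $\lessapprox e^{-\lambda^2t/2}\min(1,\lambda^2t)^{1/2}$. This is uniform in the momenta of $h'$. By Minkowski's inequality, (12) and (1), the norm of (11) is
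$$\lessapprox\lambda\|F_{h'}\|\,\lambda^{-\delta}\int_0^\infty\min(1,\lambda^2t)^{1/2}\langle t\rangle^{-1-\delta}dt\lessapprox\lambda^{1+\delta}.\qquad∎$$

## 6. The terms of high degree are small

Here a loss $N^{CN}$ is not acceptable, so we use the Fock norm.

**Lemma 7.** *$\sum_m\kappa_m\|F_m\|_{\mathcal F}\le C/N$ and $\|F_{2N}\|_{\mathcal F}\le\lambda^2$.*

*Proof.* Let $\alpha_m=\|F_m\|^2_{\mathcal F}$ and $b_m=(F_m,(\operatorname{Re}D)F_m)\ge0$. Let $1\le m\le N$. Multiply (4) by its denominator, pair it with $F_m$, and take real parts. By (2),
$$z\alpha_m+b_m=\lambda^{-1}\operatorname{Re}(AF_{m-1},F_m)=-\lambda^{-1}\operatorname{Re}(F_{m-1},B_{w'}F_m).$$
Now apply Lemma 6. We have $\|F_{m-1}\|\lessapprox1$ by Lemma 5, and $|\operatorname{Re}(D_{w'}-D)|\lessapprox\lambda^{\delta'}$ by Lemma 2. So for small $\lambda$,
$$z\alpha_m+b_m\le b_{m-1}+\lambda^{\delta'/2}.\tag{13}$$
Since $F_m$ has degree $2m+1\le3m$ and $z\ge z_0$, we have $b_m\le mz\alpha_m/22$. Hence $(1+22/m)\,b_m\le b_{m-1}+\lambda^{\delta'/2}$. Iterating,
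$$b_{N-1}\le\binom{N+21}{22}^{-1}b_0+N\lambda^{\delta'/2}\le CN^{-22}.$$
By (13) with $m=N$, we get $\|F_N\|_{\mathcal F}\le CN^{-11}$.

Now let $m=N+j$ with $1\le j\le N$. Then $\kappa_m\ge|D|$, so the denominator in (4) has modulus at least $(\lambda^2\kappa_m+|E|)/3$. By Lemma 1(b),
$$\int_{k_0}\frac{\lambda^2}{(\lambda^2\kappa_m+|c\pm\Omega|)^2}\le\frac C{\kappa_m}.$$
This also holds on large lattices, because the Riemann sums converge uniformly in $c$ and $k_0$.

Apply (4) to the symmetric kernel of $F_{m-1}$. There are $2m-1$ choices of the particle to split. In the squared Fock norm, the factorial grows by a factor at most $(2m+1)^2$, and the weight $\prod W$ by a bounded factor. Therefore
$$\|F_m\|_{\mathcal F}\le CN^2\kappa_m^{-1/2}\|F_{m-1}\|_{\mathcal F}\le N^{3-3j}\|F_{m-1}\|_{\mathcal F},$$
and so $\|F_{N+j}\|_{\mathcal F}\le CN^{-11-3j(j-1)/2}$.

Since $6j-\frac32j(j-1)\le9$ for all integers $j$, each term $\kappa_{N+j}\|F_{N+j}\|_{\mathcal F}$ is at most $CN^{-2}$. This proves the first claim. For $j=N$, the bound on $\|F_{2N}\|_{\mathcal F}$ is at most $e^{-2N^2}\le\lambda^2$ once $N$ is large. ∎

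## 7. Proof of the theorem

**Step 1: the residual.** By Lemma 4, $(\lambda^2z-\mathrm i\omega(k_*)-\mathcal L)I=I\mathcal M$, where
$$\mathcal M=\lambda^2z+\mathrm iE-\lambda(A+V+B_w)-\lambda^2\mathcal R.$$
From (4) and $\mathrm iE\tilde F=\lambda VF-\lambda\tilde F$ we obtain the identity
$$\mathcal M(F+\tilde F)=\lambda^2(z+\gamma(k_*))F_0-\lambda^2\sum_m\kappa_mF_m-\mathcal E,$$
where
$$\begin{aligned}\mathcal E={}&\sum_{m=1}^{2N}\big(\lambda B_wF_m+\lambda^2DF_{m-1}\big)+(\lambda A+\lambda^2D)F_{2N}+\lambda^2\mathcal RF\\&+\lambda\big(1-\lambda z+A+V+B_w+\lambda\mathcal R\big)\tilde F.\end{aligned}$$
We bound the four terms of $\mathcal E$ in the norm $\|\cdot\|$.

* The first is $\lessapprox\lambda^{2+\delta'}$, by Lemma 6 and $|D-D_w|\lessapprox\lambda^{\delta'}$.
* The second is $\lessapprox\lambda^3$, by Lemma 7.
* The third is $\lessapprox\lambda^3$, by (3), (5) and Lemma 5(a), because every vertex in $\mathcal R$ acts on at least two particles.
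* The fourth is $\lessapprox\lambda^{9/4}$, by (3) and Lemma 5(c).

Let $P=I(F+\tilde F)$, and note that $IF_0=F_0$. Lemmas 3 and 7 now give
$$(\lambda^2z-\mathrm i\omega(k_*)-\mathcal L)P=\lambda^2\big[(z+\gamma(k_*))F_0+Q\big],\qquad\|Q\|_{\rm Gibbs}\le C/N.\tag{14}$$
The degree one part of $F+\tilde F$ is $F_0$, and $\|F+\tilde F\|\lessapprox1$. So Lemma 3 also gives $|\langle F_0,P\rangle-W(k_*)|\lessapprox\lambda$.

**Step 2: the Laplace transform.** For a polynomial $G$, put
$$S[G](t)=e^{\mathrm i\omega(k_*)t/\lambda^2}\big\langle F_0,\,G(\psi(t/\lambda^2))\big\rangle.$$
Then $S[F_0]=S_{k_*}$. By stationarity and Cauchy–Schwarz, $|S[G](t)|\le C\|G\|_{\rm Gibbs}$ for all $t$. Equation (14) gives
$$\Big(z-\frac d{dt}\Big)S[P]=(z+\gamma(k_*))\,S_{k_*}+S[Q].$$
Differentiation under the expectation is allowed because the flow conserves $\sum_x|\psi_x|^2$, which has moments of all orders. Multiply by $e^{-zt}$ and integrate over $t\geq0$:
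$$\langle F_0,P\rangle=(z+\gamma(k_*))\int_0^\infty e^{-zt}S_{k_*}(t)\,dt+O(1/N).$$
Since $\gamma\to\Gamma$ uniformly, we have proved that for every $z\ge z_0$,
$$\lim_{\lambda\to0}\limsup_{L\to\infty}\max_{k\in\Lambda^*}\Big|\int_0^\infty e^{-zt}S_k(t)\,dt-\frac{W(k)}{z+\Gamma(k)}\Big|=0.\tag{15}$$

**Step 3: all times.** Suppose the theorem fails for some $t_0$. Then there are $\lambda_n\to0$, sizes $L_n$ and momenta $k_n$ along which the supremum in the theorem stays bounded below. Each $L_n$ can be taken as large as we like. Denote the corresponding correlations by $S^{(n)}$. By (H1), (15) and a diagonal argument, we may assume that $k_n\to k$, that $S^{(n)}(0)\to W(k)$, and that
$$\int_0^\infty e^{-zt}S^{(n)}(t)\,dt\longrightarrow\frac{W(k)}{z+\Gamma(k)}\qquad\text{for every integer }z\ge z_0.$$

By stationarity, $S^{(n)}$ is continuous and positive definite. By Bochner's theorem, $S^{(n)}(t)=\int e^{-\mathrm ity}\,d\nu_n(y)$ for a positive measure $\nu_n$ of mass $S^{(n)}(0)$. Pass to a subsequence along which $\nu_n\to\nu$ vaguely, and put $S^{(\infty)}(t)=\int e^{-\mathrm ity}\,d\nu(y)$. Since $(z+\mathrm iy)^{-1}$ vanishes as $|y|\to\infty$, for all integers $z\ge z_0$ we have
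$$\int_0^\infty e^{-zt}S^{(\infty)}(t)\,dt=\int\frac{d\nu(y)}{z+\mathrm iy}=\frac{W(k)}{z+\Gamma(k)}=\int_0^\infty e^{-zt}\,W(k)e^{-\Gamma(k)t}\,dt.$$
The Weierstrass approximation theorem, in the variable $e^{-t}$, shows that $S^{(\infty)}(t)=W(k)e^{-\Gamma(k)t}$ for all $t\ge0$. For negative times, $S^{(\infty)}(-t)=\overline{S^{(\infty)}(t)}$.

In particular, $\nu(\mathbb R)=W(k)=\lim\nu_n(\mathbb R)$. No mass is lost, so $\nu_n\to\nu$ weakly, and hence $S^{(n)}\to S^{(\infty)}$ uniformly on $[-t_0,t_0]$. As $W$ and $\Gamma$ are continuous, this contradicts the choice of the sequence. ∎
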